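\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\LL{\mathcal{L}}
\def\RR{\mathcal{R}}
\def\eps{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Optimal convergence rates for curvature flow in periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the homogenization of the forced mean curvature flow $V=-H+g(x/\eps)$ in $\R^d$, whose effective velocity is in general discontinuous at rational normals. If the periodic function $g$ has modulus of continuity $\omega$, we prove that the error is at most $C(\int_\eps^1ds/\omega(s))^{-1}$, on every bounded time interval and through singularities. This rate is optimal for every $\omega$. In particular, it is $1/|\log\eps|$ for Lipschitz forcings, and convergence holds in the whole class exactly when $\omega$ satisfies the Osgood condition. For smooth $g$ the rate is algebraic, with an exponent of order $1/d$. For uniformly convex planar curves the optimal exponent is $2/7$.
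\end{abstract}

\section{Introduction}

This paper deals with a hypersurface of $\R^d$, $d\ge2$, moving by mean curvature through a periodic medium. Its outer normal velocity is
\begin{equation}\label{law}
V=-H+g\left(\frac x\eps\right),
\end{equation}
where $H$ is the mean curvature and $g$ is a continuous $\Z^d$-periodic function, of any sign, with mean $\bar g$.

The limit $\eps\to0$ was studied in the plane by Cesaroni, Novaga and Valdinoci \cite{CNV}. They proved convergence, for a short time, when the curve is a periodic graph and $g$ is a bounded function of the horizontal variable. Building on \cite{CB,DKY} they also treated straight lines, and for general data they formally derived the law
\begin{equation}\label{efflaw}
V=-H+\bar c(\nu).
\end{equation}
Here $\bar c(\nu)=\bar g$ if the normal $\nu$ is irrational, while for rational $\nu$ it is a harmonic mean or zero. A crystalline version of the problem is considered in \cite{BMN}, and a semilinear model in \cite{CDN}. Morfe \cite{M} homogenized unforced flows whose effective coefficients are discontinuous at rational normals, and forced flows starting from hyperplanes. More is known when $H$ is replaced by $\eps H$, so that the limit is of first order: see \cite{LS,CM}, and \cite{J,FI} for error estimates. We are not aware of a published error estimate for \eqref{law}.

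In Section \ref{secloc} we introduce the level set solutions $u^\eps$ of \eqref{law} and the limit $\bar u$, which for $\bar g\ge0$ is the smallest supersolution of \eqref{efflaw}, and we construct local barriers. In Section \ref{secerr} we prove our main result, Theorem \ref{main}. It states that, if $g$ has modulus of continuity $\omega$, then for compact or periodic fronts and for every $T$
\begin{equation}\label{rate}
\|u^\eps-\bar u\|_{L^\infty(\R^d\times[0,T])}\le \frac{C}{I(\eps)},\qquad I(\eps):=\int_\eps^1\frac{ds}{\omega(s)}.
\end{equation}
Theorem \ref{optimal} shows that \eqref{rate} is optimal for every $\omega$, and that $u^\eps$ may have no limit at all if $I(0)<\infty$. Thus the bounded measurable forcings allowed in the special setting of \cite{CNV} cannot be allowed in general. For Lipschitz $g$, which is the class in which the problem is posed in \cite{CNV}, the optimal rate is $1/|\log\eps|$. A bound of this order was obtained for scalar ordinary differential equations in \cite{IM}.

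For $g\in C^{1,1}$ the error is at most $C\eps^{1/(400d)}$ (Corollary \ref{cor}), and even for analytic $g$ the exponent cannot exceed $1/d$ (Proposition \ref{snake}). In Section \ref{secconv} we find the exact exponent for smooth $g$ and uniformly convex planar curves: it is $2/7$ (Theorems \ref{convex} and \ref{convexopt}). The exact exponent for smooth $g$ and general fronts is left open.

The proofs use perturbed test functions \cite{E}, on neighbourhoods of a definite size as in \cite{CS}. As in \cite{GSS,M}, distances are measured by a convex body which is flattened in the exceptional directions. The main new step is the proof of Proposition \ref{avoid}. A front can move faster than $\bar c(\nu)$ at a point with rational normal $\nu$ only if this point is connected to a more advanced part of the front. We show that the same connection forces every front lying ahead to move with speed close to $\bar g$.

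\section{Local estimates}\label{secloc}

\subsection{Level set formulation}

For $p\ne0$ let $P_p$ be the orthogonal projection onto $p^\perp$, and let $\Delta_p\phi=\tr(P_pD^2\phi)$. The level set equation of \eqref{law} is
\begin{equation}\label{level}
u_t=\Delta_{Du}u+g(x/\eps)|Du|,\qquad u(\cdot,0)=u_0.
\end{equation}
We refer to \cite{CIL,G} for the theory of viscosity solutions. A modulus $\omega$ is a continuous, concave, nondecreasing function on $[0,\infty)$ which vanishes exactly at $0$. We fix $T>0$ and $\LL=\Z^{d_0}\times\{0\}$, with $0\le d_0\le d$, and we assume that
\begin{equation}\label{data}
\text{$u_0$ is Lipschitz, $\LL$-periodic, and locally constant outside $\LL+B_R$.}
\end{equation}
We take $\eps\le1/2$, with $1/\eps\in\mathbb N$ if $d_0\ge1$. Compact fronts correspond to $d_0=0$. A periodic Lipschitz graph $x_d=w_0$ corresponds to $d_0=d-1$, with $u_0$ a truncation of $w_0-x_d$. Unless otherwise stated, constants $C$ depend only on $d,\omega,\|g\|_\infty,R,T$ and $\operatorname{Lip}u_0$, and $\|u^\eps-\bar u\|$ is the supremum norm on $\R^d\times[0,T]$.

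A \emph{solution} $u^\eps$ of \eqref{level} is a bounded $\LL$-periodic function whose semicontinuous envelopes $(u^\eps)^*$ and $(u^\eps)_*$ are a subsolution and a supersolution, and equal $u_0$ at $t=0$. Solutions exist by Perron's method. They are unique if $g$ is Lipschitz; otherwise our results apply to all of them.

We write $\av G$ for the mean of a continuous periodic function $G$ of one variable. We set $c[G]=\av{1/G}^{-1}$ if $G$ has no zeros, and $c[G]=0$ otherwise. This number is nondecreasing in $G$, and lies between $0$ and $\av G$. If $e=k/|k|$, with $k\in\Z^d$ primitive, let $g_e(s)$ be the mean of $g$ on $\{y\cdot e=s\}$. It has period $1/|k|$, mean $\bar g$ and modulus $\omega$. For the other unit vectors we let $g_e\equiv\bar g$. We define
\[
\bar c(e)=c[g_e],\qquad \Lambda(\sigma)=\sup_{|e|=1}\big(c[g_e+\sigma]-c[g_e-\sigma]\big)\ge2\sigma .
\]

In what follows $n$ is a large integer, and $g^n$ is a trigonometric polynomial with frequencies $|k|\le n$ and mean $\bar g$, such that $\|g-g^n\|_\infty\le\sigma$ for some $\sigma\in(0,1]$. One can take $\sigma=C\omega(1/n)$, by convolving $g$ with a rescaled Schwartz kernel whose Fourier transform is supported in the unit ball. The \emph{resonant directions} are
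\[
\RR=\{k/|k|:\ k\in\Z^d,\ 0<|k|\le n\}.
\]
The sine of the angle between two nonparallel ones is at least $n^{-2}$, and
\begin{equation}\label{nonres}
|\bar c(\nu)-\bar g|\le\sigma\qquad\text{for }\nu\notin\RR .
\end{equation}

Let $\bar g\ge0$. Then $0\le\bar c\le\bar g$, and $\bar c$ is lower semicontinuous by \eqref{nonres}. Choose smooth even functions $c_j\uparrow\bar c$ on the sphere, let $u_j$ be the level set solution of $V=-H+c_j(\nu)$ with datum $u_0$, and set $\bar u=\sup_ju_j$. By stability and comparison for the equations with forcing $c_j$, this is the smallest bounded supersolution of
\[
u_t=\Delta_{Du}u+\bar c(Du/|Du|)\,|Du|,\qquad u(\cdot,0)\ge u_0 .
\]
If $\bar g<0$ we define $\bar u$ through the symmetry $(u,g)\mapsto(-u,-g)$.

A closed set $E\subset\R^d\times[0,\infty)$, with time sections $E_t$, is a \emph{subflow} for a forcing $F$ if its characteristic function is a subsolution of the corresponding level set equation. If the restriction of a $C^2$ function $\phi$ to $E\cap\{t\le t_0\}$ has a local maximum at $(x_0,t_0)$, with $t_0>0$ and $p=D\phi\neq0$, then at this point
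\begin{equation}\label{test}
-\phi_t\le-\Delta_p\phi+F|p| .
\end{equation}
Let $f\in\{g,-g\}$. An \emph{$(f,\eps)$-subflow} is a subflow for $f(x/\eps)$. An \emph{$(f,0)$-subflow} is a subflow for the constant $\|g\|_\infty$ which satisfies \eqref{test} with $F=c[f_{p/|p|}]$. The sets $\{(u^\eps)^*\ge\lambda\}$ and $\{(u^\eps)_*\le\lambda\}$ are $(g,\eps)$- and $(-g,\eps)$-subflows. If $\bar g\ge0$, the sets $\{u_j\ge\lambda\}$ and $\{\bar u\le\lambda\}$ are $(g,0)$- and $(-g,0)$-subflows.

Comparison with shrinking balls gives, for $\varrho\le1$ and $s\le t$,
\begin{equation}\label{ball}
B_\varrho(x)\cap E_s=\emptyset\quad\Longrightarrow\quad B_{\varrho-C(t-s)/\varrho}(x)\cap E_t=\emptyset .
\end{equation}
Hence $E_t$ lies within distance $C\sqrt{t-s}$ of $E_s$ for $t\le T$, and all the above functions equal $u_0$ outside $\LL+B_{R'}$, for some $R'\le C$. Accordingly, all our subflows are $\LL$-periodic and satisfy $\partial E_t\subset\LL+B_{R'}$ for $t\le T$.

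\subsection{Barriers near a resonant direction}

Fix $e\in\RR$ and $f=\pm g$, and write $h=x\cdot e$ and $x'=P_ex$. Let $\chi$ be the trigonometric polynomial with zero mean such that $\Delta_e\chi=f^n(y)-f^n_e(y\cdot e)$ and no frequency of $\chi$ is parallel to $e$. Its frequencies satisfy $|P_ek|\ge1/n$, so $\|\chi\|_{C^2}\le Cn^{d+4}$. We set
\[
N=n^{2d+9},\qquad \hat h=h+\eps^2\chi(x/\eps),
\]
with $\hat h=h$ if $\eps=0$. We assume $\eps\le N^{-2}$, so that $|\hat h-h|\le\eps/2$. A function $w(x',t)$ \emph{touches $E$ from above} at $(x_0,t_0)\in E$, $t_0>0$, if $\hat h\le w$ on $E\cap\{t\le t_0\}$ near this point, with equality at the point.

\begin{lemma}\label{reduce}
Let $\eps>0$. If $w$ touches an $(f,\eps)$-subflow from above at a point where $|Dw|\le1/4$, then at this point
\[
w_t\le\Delta w+f_e(w/\eps)+2\sigma+N(|Dw|+\eps)(1+|D^2w|).
\]
\end{lemma}

\begin{proof}
Inequality \eqref{test} for $\phi=\hat h-w$ reads $w_t\le\Delta_pw-\Delta_p\chi+f|p|$, where $|p-e|\le|Dw|+Cn^{d+4}\eps$. Replacing $p$ by $e$ costs at most $C|p-e|(n^{d+4}+|D^2w|)$. Moreover
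\[
f-\Delta_e\chi\le f_e^n(h/\eps)+\sigma\le f_e(\hat h/\eps)+2\sigma+Cn^{d+5}\eps,
\]
since $|(f^n_e)'|\le Cn$ by Bernstein's inequality.
\end{proof}

\begin{lemma}\label{planes}
Let $E$ be a $(g,\eps)$-subflow, with $\eps\ge0$. The $(\hat h,t)$-plane is foliated by graphs of functions $w(t)$ which cannot touch $E$ from above, and which satisfy
\[
w(t)-w(s)\le\big(\bar c(e)+\Lambda(3\sigma+N\eps)\big)(t-s)+\eps\qquad\text{for }s\le t.
\]
\end{lemma}

\begin{proof}
If $\eps=0$ we take $w'=\bar c(e)+\sigma$. Otherwise we solve $w'=G(w/\eps)$, where $G$ is smooth, has the period of $g_e$, and $2\sigma<G-g_e-N\eps\le3\sigma$. Then $|w(t)-w(s)-c[G](t-s)|\le\eps$, and Lemma \ref{reduce} applies.
\end{proof}

For slopes of size $\sqrt{a\eps}$ we need the following profiles. When $G$ has a sign, they are the travelling waves studied in \cite{CDN}.

\begin{lemma}\label{profile}
Let $G$ be smooth, with period at most $1$ and $|G|\le C$. Let $a\ge0$ and $0<\mu\le1$. For each of the following statements there is a positive periodic function $z$, with the period of $G$ and $\av{1/z}=1$, for which it holds.
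\begin{itemize}
\item[(i)] $az'+G/z\le\max\{\av G,c[G+\mu]\}+\mu$, and $z$, $1/z$, $(1+a)|z'|$ are bounded by $C(1+\|G'\|_\infty)\mu^{-3}$.
\item[(ii)] If $a\ge C$, then $az'+G/z\le\av G+C/a$, and $z$, $1/z$, $(1+a)|z'|$ are bounded by $C$.
\item[(iii)] If $a>0$ and $G$ is negative and nonconstant, then $az'+G/z<c[G]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $F$ be smooth on $(0,\infty)$, with $F'\ne0$ and with range containing that of $G$. The equation $\frac a2y'=F(y)-G$ has a unique periodic solution with values in $F^{-1}([\min G,\max G])$. Indeed, for $a>0$ this interval is invariant under the forward or the backward flow, which is a contraction on it. We have $|ay'|\le C$. At the extrema of $y'$ we have $F'(y)y'=G'$, so that $|y'|\le\|G'\|_\infty/\min|F'(y)|$. We set $z=\sqrt y$.

Suppose first that $\max G>-\mu$. We take $c=\av G_++\mu$ and $F=cz-\mu/z$. Then $\mu/C\le z\le C/\mu$ and $F'\ge\mu^2/C$. Averaging the equation gives
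\[
c\av z=\mu\av{1/z}+\av G.
\]
If $\av{1/z}<1$, then $\av z>1$ and $c<\mu+\av G$, which is false. We can therefore add a constant in $[0,1]$ to $y$ so that $\av{1/z}=1$. This preserves the bounds and the inequality $azz'+G\le cz$. Since $c[G+\mu]\ge0$, we obtain (i).

Suppose now that $G\le-\mu$. We take $F=cz$ with $c\in[\min G,\max G]$, and the same bounds hold. At the two endpoints we have $z\le1$ and $z\ge1$ respectively, so by continuity some $c$ gives $\av{1/z}=1$. Then $az'+G/z=c$, hence $\av{G/z^2}=c$, and
\[
1=\av{1/z}^2\le\av{|G|/z^2}\av{1/|G|}=c/c[G].
\]
Thus $c\le c[G]$, which gives (i). Equality forces $G/z$ to be constant, and for $a>0$ this makes $z$ and $G$ constant. This proves (iii).

For (ii) we solve $\frac a2y'=\av G-G$, normalized by $\av{1/z}=1$. Then $z=1+O(1/a)$ and $az'+G/z=\av G/z$.
\end{proof}

\begin{lemma}\label{speed}
Let $E$ be an $(f,\eps)$-subflow, with $0<\eps\le\kappa\le1$, and let $|V|\le C$. Assume that $h-\varphi(x')-Vt$ attains at $(x_0,t_0)$ its maximum on $E\cap(\bar B_\lambda(x_0)\times[t_0-\lambda^2,t_0])$, where $C\sqrt{\eps/\kappa}\le\lambda\le\sqrt{t_0}$, and that $|D^2\varphi|\le\kappa$ on this ball. Set
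\[
a=|D\varphi(x_0')|^2/\eps,\qquad\theta=|D\varphi(x_0')|+\sqrt\eps .
\]
Let $z>0$ have period at most $1$ and $\av{1/z}=1$, and let $z,1/z,(1+a)|z'|\le Z$. If $NZ^4\theta\le1$, then
\[
V\le\max\Big(az'+\frac{f_e+2\sigma}{z}\Big)+CZ\sqrt\kappa+CNZ^4\theta .
\]
\end{lemma}

\begin{proof}
Let $\Phi(Y)=\int_0^Y1/z$, so that $|\eps\Phi(\hat h/\eps)-h|\le2\eps$, and let
\[
\tilde\varphi=\varphi+Vt+\kappa|x'-x_0'|^2+\kappa(t_0-t).
\]
Let $b$ be the maximum of $\eps\Phi(\hat h/\eps)-\tilde\varphi$ on the same set. At a maximum point we have $\kappa|x'-x_0'|^2+\kappa(t_0-t)\le4\eps$, and $h-\varphi-Vt$ is within $4\eps$ of its maximum. So this point is not on the parabolic boundary, and $w=\eps\Phi^{-1}((\tilde\varphi+b)/\eps)$ touches $E$ from above there. Moreover $|D\tilde\varphi-D\varphi(x_0')|\le6\sqrt{\kappa\eps}$, so $\hat a=|D\tilde\varphi|^2/\eps$ satisfies $|\hat a-a|\le C\sqrt\kappa(1+a)$. With $z$ evaluated at $w/\eps$, we have
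\[
w_t=z(V-\kappa),\qquad Dw=zD\tilde\varphi,\qquad D^2w=zD^2\tilde\varphi+\eps^{-1}zz'D\tilde\varphi\otimes D\tilde\varphi .
\]
Hence $|Dw|\le CZ\theta$, $|D^2w|\le CZ^2$ and $\Delta w\le z(\hat az'+C\kappa)$. We apply Lemma \ref{reduce} and divide by $z$.
\end{proof}

\subsection{Contact points}\label{seccontact}

Let $E$ be a $(g,\eps_1)$-subflow and $D$ a $(-g,\eps_2)$-subflow, with $\eps_1,\eps_2\ge0$. Let $K\ni0$ be compact and convex, let $0<\Theta\le C$, and set $m(t)=\dist(E_t+K,D_t)$. Suppose that $m(0)\ge(T+2)\Theta$, and that $E_t$ meets $D_t$ for some $t\le T$.

Let $t_0$ be the infimum of the times at which $m(t)\le(T+1-t)\Theta$. By \eqref{ball} and by compactness modulo $\LL$, equality holds at $t_0$ and the distance is attained. We thus find $x_0\in E_{t_0}$, $y_0\in D_{t_0}$, $k_0\in K$ and a unit outer normal $\nu$ to $K$ at $k_0$ such that, with $m_0=m(t_0)\ge\Theta$,
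\begin{equation}\label{contact}
y_0=x_0+k_0+m_0\nu,\qquad m(t)\ge m_0+\Theta(t_0-t)\quad\text{for }t\le t_0 .
\end{equation}
We call this a \emph{contact}. By \eqref{ball}, $t_0\ge\Theta^2/C$.

\begin{lemma}\label{double}
Assume that $4\sigma\le\Theta$, $0<s\le\Theta/n$ and $\eps_1,\eps_2\le s^{7/2}n^{-2d}$. If $n\ge C$, then $\dist(\nu,\RR)<s$ at every contact. The same holds if $D$ is instead a subflow for the constant $-\bar g$.
\end{lemma}

\begin{proof}
Suppose that $\dist(\nu,\RR)\ge s$, so that $|P_\nu k|\ge s|k|/2$ for $0<|k|\le n$. We solve $\Delta_\nu\chi=g^n-\bar g$ by Fourier series, and obtain
\begin{equation}\label{chi}
|\chi|+|D\chi|\le\frac{Cn^d}{s^2},\qquad |P_\nu D\chi|\le\frac{Cn^d}s,\qquad
|\Delta_{\nu'}\chi-\Delta_\nu\chi|\le\frac{Cn^d}s|\nu'-\nu|
\end{equation}
for unit vectors $\nu'$ with $|\nu'-\nu|\le s$. Let $\Psi(q)=|q-k_0|+|q-y_0+x_0|^2/s$. We maximize
\[
\eps_1^2\chi(x/\eps_1)-\eps_2^2\chi(y/\eps_2)-\Psi(y-x)-s|x-x_0|^2-(\Theta-s)t
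\]
over $x\in E_t$, $y\in D_t$, $t\le t_0$. The corrector is omitted for a subflow without oscillations. The correctors are $O(s^5n^{-3d})$, so by \eqref{contact} a maximum point satisfies
\[
|x-x_0|\le Cs^2n^{-d},\qquad t_0-t\le Cs^4,\qquad |D\Psi-\nu|\le Cs^2n^{-d},\qquad|D^2\Psi|\le C/s .
\]
Subtracting $\beta/(t_0-t)$ with $\beta$ small, as \eqref{ball} allows, we may assume that $t<t_0$.

The theorem on sums \cite[Theorem 8.3]{CIL} now gives numbers $b_1+b_2\ge\Theta-s$ and matrices $X_1+X_2\le0$, with $|X_i|\le C/s$, such that
\begin{align*}
b_1&\le\tr(P_{p_1}X_1)-\Delta_{p_1}\chi+g|p_1|+Cs,& p_1&=D\Psi+\eps_1D\chi-2s(x-x_0),\\
b_2&\le\tr(P_{p_2}X_2)+\Delta_{p_2}\chi-g|p_2|,& p_2&=D\Psi+\eps_2D\chi .
\end{align*}
By \eqref{chi}, $|p_i-\nu|\le Cs^{3/2}$ and $|P_\nu p_i|\le Cs^2n^{-d}$. Therefore
\[
b_1\le\tr(P_\nu X_1)+\bar g+\sigma+Cs,\qquad b_2\le\tr(P_\nu X_2)-\bar g+\sigma+Cs .
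\]
For a subflow without oscillations the corresponding inequality follows from \eqref{nonres}, because no direction near $p_i$ is resonant. Adding, we get $\Theta\le2\sigma+Cs$, which is false for large $n$.
\end{proof}

\section{The homogenization error}\label{secerr}

\subsection{Almost flat fronts}

Here and in Section \ref{secrate} we take $\sigma=C\omega(1/n)\ge1/n$ and
\[
\rho=n^{-6},\qquad\kappa=n^{-20d},\qquad\tau=\kappa\rho^4,\qquad\delta=\tau\rho^d,\qquad\eta=C_1\Lambda(5\sigma),
\]
where $C_1$ and then $n$ are large. We consider $0\le\eps\le\delta^5$. Notice that $\delta\ge n^{-38d}$.

\begin{lemma}\label{flat}
Let $E$ be an $(f,\eps)$-subflow, $e\in\RR$ and $|h_0|\le\rho/2$; the origin of the coordinates $(x',h)$ is arbitrary. Assume that $E_0$ does not meet $\{|x'|\le6\rho,\ h_0<h\le4\rho\}$, and let $E'=E\cap\{h\le\rho,\ t\le\tau\}$.
\begin{itemize}
\item[(a)] On $E'\cap\{|x'|\le3\rho\}$ we have $h\le h_0+(\max\{\bar f,c[f_e]\}+\eta)t+\delta\rho$.
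\item[(b)] Let $h_1\ge h_0$. If $h\le h_1+(\bar f+\eta)t$ on $E'\cap\{|x'|\le2\rho\}$, then $h\le h_1+(\bar f+\eta)t+7\delta\rho$ on $E'\cap\{|x'|\le3\rho\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Sigma=E\cap\{|x'|\le5\rho,\ h\le3\rho,\ t\le\tau\}$. By \eqref{ball}, $h\le h_0+Ct/\rho$ on $\Sigma$. Set $q(s)=\kappa(s-3\rho)_+^3/(20\rho)$, and let
\begin{align*}
\varphi&=h_0+q(|x'|),&V&=\max\{\bar f,c[f_e]\}+\eta&&\text{in case (a)},\\
\varphi&=h_1+q(|x'|)+2\delta|x'|,&V&=\bar f+\eta&&\text{in case (b)}.
\end{align*}
It suffices to show that $h-\varphi-Vt\le\delta\rho$ on $\Sigma$.

If this fails, then $\delta\rho<Ct/\rho-q(|x'|)$ at a maximum point. Since $q(4\rho)\gg\tau/\rho$, this point satisfies $|x'|<4\rho$, $h\le\rho$ and $t>\delta^2$. In case (b) it also satisfies $|x'|>2\rho$, so that $|D\varphi|\ge2\delta$. Within distance $\delta$ of this point we have $|D\varphi|,|D^2\varphi|\le\kappa$.

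If $\eps=0$, the normal is either $e$ or nonresonant, and it is not $e$ in case (b). Then \eqref{test} and \eqref{nonres} give a contradiction. If $\eps>0$, we apply Lemma \ref{speed} with $\lambda=\delta$. We take the profile of Lemma \ref{profile} for $G=f_e^n+3\sigma$ and $\mu=1/n$, using (i) in case (a), and (ii) in case (b), where $a\ge\delta^2/\eps\ge n$. Here $Z=Cn^4$ and $\theta\le2\kappa$. We obtain
\[
V\le V-\eta+\Lambda(5\sigma)+C/n,
\]
which is false if $C_1$ is large.
\end{proof}

\subsection{The rate of convergence}\label{secrate}

\begin{proposition}\label{avoid}
Let $\bar g\ge0$ and $\eps_1,\eps_2\in[0,\delta^5]$. Let $E$ be a $(g,\eps_1)$-subflow and $D$ a $(-g,\eps_2)$-subflow. If $\dist(E_0,D_0)\ge(6T+14)\eta$, then $E_t\cap D_t=\emptyset$ for all $t\le T$.
\end{proposition}

\begin{proof}
Let $\Theta=6\eta$ and
\[
K=\big\{k\in\bar B_{2/n}:\ k\cdot e+2\delta|P_ek|\le1/n\ \text{ for all }e\in\RR\big\}.
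\]
If the conclusion fails there is a contact, and by Lemma \ref{double} we have $|\nu-e|<\delta$ for some $e\in\RR$. Set $c=\bar c(e)\in[0,\bar g]$.

\emph{Step 1: the geometry of the contact.}
We have $e\cdot e'\le1-n^{-4}/2$ for every other $e'\in\RR$. So, in $B_{20\rho}(e/n)$, the set $K$ is defined by the constraint for $e$ alone. The vertex $e/n$ is the only point at which $k\cdot\nu$ is maximal under this constraint. Hence $k_0=e/n$.

We translate $E$ by $-x_0$ and $D$ by $-y_0$, and we shift time so that $t_0=\tau$. Then $0\in E_\tau\cap D_\tau$. By \eqref{contact}, if $x\in E_0$ and $y\in D_0$, the point $y-x-\Theta\tau e+e/n$ is not interior to $K$. Since $38\delta\rho\le\eta\tau$, it follows that
\begin{equation}\label{gap}
(y-x)\cdot e\ge5\eta\tau\qquad\text{if }x\in E_0,\ y\in D_0,\ |x-y|\le19\rho .
\end{equation}

\emph{Step 2: a chain in $E$.} Let
\[
\Gamma=\{(x,t)\in E:\ 0\le t\le\tau,\ -(c+\eta)(\tau-t)-\delta\le h\le\bar g\tau\}.
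\]
A point of $\Gamma$ is \emph{terminal} if $t=0$ or $h=\bar g\tau$. A \emph{chain} is a finite sequence $(x_i,t_i)\in\Gamma$, starting at $(0,\tau)$, with $|x_{i+1}-x_i|\le\rho$. We claim that some chain reaches a terminal point in $J\le C\rho^{-d}$ steps.

Let $U$ be the translate of $\LL+B_{R'+1}$ which contains the unit neighbourhoods of the sets $\partial E_t$, and let $\LL_e=\LL\cap e^\perp$. A point of $\Gamma$ with $x\notin U$ has $B_1(x)\subset E_t$, so it is one step away from a terminal point. Every $l\in\LL\setminus\LL_e$ satisfies $|l\cdot e|\ge1/n$, so the quotient $\{|h|\le2\rho\}/\LL_e$ embeds in $\R^d/\LL$. By volume, a subset of $U\cap\{|h|\le\rho\}$ which is $\rho$-separated modulo $\LL_e$ has at most $C\rho^{-d}$ points. The set $\Gamma$ is $\LL_e$-invariant, so the points with even index in a shortest chain to a terminal point are $\rho$-separated modulo $\LL_e$. This bounds $J$, provided that such a chain exists.

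Suppose that it does not. The set $\Gamma_0$ of points reached by chains is open and closed in $\Gamma$. It lies over $U$, so it is compact modulo $\LL_e$. Since $\hat h$ is $\LL_e$-periodic, there is a highest leaf of the foliation of Lemma \ref{planes} which meets $\Gamma_0$. This leaf is not below the one through the point $(0,\tau)$, so at a common point we have
\[
h\ge-(c+\eta)(\tau-t)-2\eps_1.
\]
This point is neither terminal nor on the lower boundary of $\Gamma$. Hence the leaf touches $E$ from above, a contradiction. The claim is proved.

\emph{Step 3: the chain pushes $D$.}
Let $h_i=x_i\cdot e-(\bar g+\eta)t_i-\delta$. By Lemma \ref{flat}(a), $E_0$ contains a point with $|x'-x_i'|\le6\rho$ and $h_i<h\le4\rho$. From the definition of $\Gamma$ and of terminal points,
\[
h_i\ge-(\bar g+2\eta)\tau\quad\text{for all }i,\qquad h_J\ge-(c+2\eta)\tau .
\]
By \eqref{gap}, the points of $D_0$ with $|x'-x_i'|\le6\rho$ and $h\ge-4\rho$ satisfy $h\ge(3\eta-\bar g)\tau$. For $i=J$ they satisfy $h\ge(3\eta-c)\tau$.

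We now apply Lemma \ref{flat} to $D$, with $f=-g$ and with the direction $-e$. By part (a), the points of $D_t$ with $|x'-x_J'|\le3\rho$ and $h\ge-\rho$ satisfy, for $t\le\tau$,
\[
h\ge(3\eta-c)\tau+(c-\eta)t-\delta\rho\ge(3\eta-\bar g)\tau+(\bar g-\eta)t-\delta\rho .
\]
Part (b) carries the last inequality from $x_{i+1}'$ to $x_i'$, with a loss of $7\delta\rho$. After $J$ steps we evaluate it at $(0,\tau)\in D$, and find
\[
0\ge2\eta\tau-(7J+1)\delta\rho\ge(2\eta-C\rho)\tau>0 .
\]
This contradiction concludes the proof.
\end{proof}

\begin{theorem}\label{main}
Let $g$ be $\Z^d$-periodic with modulus of continuity $\omega$, let $u_0$ satisfy \eqref{data}, and let $\alpha=1/(200d)$. Every solution $u^\eps$ of \eqref{level} satisfies
\[
\|u^\eps-\bar u\|\le C\Lambda\big(C\omega(\eps^\alpha)\big)\qquad\text{and}\qquad
\|u^\eps-\bar u\|\le C\left(\int_\eps^1\frac{ds}{\omega(s)}\right)^{-1}.
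\]
\end{theorem}

\begin{proof}
We may assume that $\bar g\ge0$ and that $\eps$ is small. Let $n=\lceil\eps^{-\alpha}\rceil$, so that $\eps\le\delta^5$. Since $u_0$ is Lipschitz, for every $\lambda$ and $j$ Proposition \ref{avoid} applies to the two pairs
\[
\{(u^\eps)^*\ge\lambda+C\eta\},\ \{\bar u\le\lambda\}\qquad\text{and}\qquad
\{u_j\ge\lambda+C\eta\},\ \{(u^\eps)_*\le\lambda\}.
\]
Thus $(u^\eps)^*-C\eta\le\bar u\le(u^\eps)_*+C\eta$, which is the first estimate.

To bound $\Lambda$, we observe that $s\mapsto c[g_e+s]$ vanishes on $[-\max g_e,-\min g_e]$, and is concave to the right of this interval, because the harmonic mean is concave. There, its increment on an interval of length $2\sigma$ is at most
\begin{equation}\label{incr}
c[g_e-\min g_e+2\sigma]\le\left(\int_0^1\frac{ds}{2\sigma+\omega(s)}\right)^{-1}.
\end{equation}
Here we used that $g_e$ has modulus $\omega$ and period at most $1$. The left half-line is symmetric. Keeping only $s\ge\eps^\alpha$ in the integral, we get $\Lambda(C\omega(\eps^\alpha))\le C/I(\eps^\alpha)$. Finally $s/\omega(s)$ is nondecreasing, so $x\mapsto I(e^{-x})$ is concave and $I(\eps^\alpha)\ge\alpha I(\eps)$.
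\end{proof}

If $I(0)=\infty$, the proof also shows that $\bar u$ is continuous.

\begin{corollary}\label{cor}
If $g$ is Lipschitz, then $\|u^\eps-\bar u\|\le C/|\log\eps|$. If $g\in C^{1,1}$, then $\|u^\eps-\bar u\|\le C\eps^{1/(400d)}$, where $C$ also depends on $\|g\|_{C^{1,1}}$.
\end{corollary}

\begin{proof}
The first claim is immediate. For the second, $g_e-\min g_e$ grows at most quadratically away from a minimum point. So $\omega(s)$ can be replaced by $Cs^2$ in \eqref{incr}, and $\Lambda(\sigma)\le C\sqrt\sigma$ for $\sigma\le1$.
\end{proof}

\subsection{Lower bounds}

\begin{theorem}\label{optimal}
Let $\omega$ be any modulus, let $u_0$ be the truncation of $-x_d$ at $\pm1$, and let $1/\eps\in\mathbb N$.
\begin{itemize}
\item[(i)] There is a periodic $g$ with modulus $C\omega$ such that, for small $\eps$, every solution satisfies $\|u^\eps-\bar u\|\ge1/(CI(\eps))$.
\item[(ii)] If $I(0)<\infty$, there is a periodic $g$ with modulus $C\omega$ such that no family of solutions $u^\eps$ converges pointwise as $\eps\to0$.
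\end{itemize}
\end{theorem}

\begin{proof}
We write $\|Y\|=\dist(Y,\Z)$ and take
\[
g(x)=\omega(\|x_d\|)+4\pi^2(1+B(x_d))\cos2\pi x_1 .
\]
For (i) we let $B=0$. For (ii) we choose a sequence $\eps_j$, with $\eps_1$ small, $\eps_{j+1}\le\eps_j/4$ and $\omega(\eps_{j+1})/\omega(\eps_j)\to0$; then also $\eps_{j+1}/\eps_j\to0$. We choose $\beta\in C_c^\infty(1/2,2)$ with $4\pi^2\int_0^1\beta(\cos2\pi y)\cos2\pi y\,dy=3$, and let $B$ be the periodic extension of
\[
-\sum_{i\text{ even}}\omega(\eps_i)\beta(Y/\eps_i).
\]
The terms have disjoint supports and modulus $C\omega$. In both cases $\bar g>0$ and $\bar c(e_d)=0$, so $\bar u=u_0$.

Set $b=\omega(\eps)\ge\eps/C$. For a graph $x_d=\eps Y(y,s)$, with $y=x_1/\eps$, $s=t/\eps$ and $Y_y,Y_{yy}=O(\eps)$, the law \eqref{law} reads
\[
Y_s=\mathcal A+O(\eps^2),\qquad \mathcal A:=Y_{yy}/\eps+g(y,Y).
\]

\emph{A moving subsolution.} In case (ii) we take $\eps=\eps_j$ with $j$ odd, and let $B_1$ be the sum of the terms with $i<j$. Then $B-B_1=o(b)$ and $\eps|B_1'(Y)|=o(\omega(\|Y\|))$, uniformly. In case (i) we let $B_1=0$.

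Let $\phi$ be smooth, with $0<\phi(z)\le\min\{1,|z|\}$ for $z\neq0$, and $\phi(z)=1$ for $|z|\ge2$. Let $\xi(\cdot,z)$ be the periodic solution with zero mean of
\[
\xi_{yy}=\bar\phi(z)-\phi(z+\cos2\pi y),\qquad\bar\phi(z)=\int_0^1\phi(z+\cos2\pi y)\,dy\ge1/C .
\]
It vanishes for $|z|\ge3$. For $|S|\le1/2$ we set
\[
Y=S+\eps(1+B_1(S))\cos2\pi y+\eps b\,\xi(y,S/\eps),
\]
and we extend $Y-S$ periodically in $S$. Then $\partial_SY=1+o(1)$.

If $|S|\le3\eps$, the concavity of $\omega$ gives $\omega(|Y|)\ge b\phi(Y/\eps)$, and so $\mathcal A\ge b\bar\phi-o(b)$. If $\|S\|\ge3\eps$, then $|Y-S|\le2\eps$ and
\[
\mathcal A\ge\omega(\|Y\|)-C|B(Y)-B_1(S)|\ge\omega(\|S\|)/4 .
\]
We therefore obtain a strict subsolution by solving $S'=\omega(\max\{\eps,\|S\|\})/C$, $S(0)=-1$. It advances by one period in a time at most $CI(\eps)$. Comparing it with the subflows $\{(u^\eps)_*\le\lambda\}$, $\lambda<0$, we find that $u^\eps(x,T)\ge0$ for $x_d\le1/(CI(\eps))$. This proves (i).

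\emph{A stationary supersolution.} In case (ii) let $\eps=\eps_j$ with $j$ even. Take $Y=\eps\cos2\pi y+\eps b\,\xi(y)$, where $\xi$ is periodic and $\xi''=4\pi^2\beta(\cos2\pi y)\cos2\pi y-3$. We have $\omega(|Y|)\le2b$ and $B(Y)=-b\beta(\cos2\pi y)+o(b)$, so $\mathcal A\le-b+o(b)$. This graph and its translates by $\eps\Z e_d$ are strict supersolutions, hence $u^\eps\le u_0+C\eps$. Along odd $j$, on the other hand, $u^\eps(\cdot,T)\ge0$ up to the fixed height $1/(CI(0))$. This proves (ii).
\end{proof}

\begin{proposition}\label{snake}
Let $g(x)=1-\cos2\pi x_d$. For every small $\eps$ with $1/\eps\in\mathbb N$ there is a $\Z^{d-1}$-periodic, $1$-Lipschitz function $w_0$, with $|w_0|\le1$, such that $\|u^\eps-\bar u\|\ge\eps^{1/d}/C$ when $u_0$ is the truncation of $w_0(x')-x_d$ at $\pm1$.
\end{proposition}

\begin{proof}
Here $\bar c(\pm e_d)=0$, and $\bar c=1$ elsewhere. Let $\ell=\eps^{1/(2d)}$. Take a simple path through all the vertices of a cubic grid of mesh $50\ell$ in $[1/4,3/4]^{d-1}$, and let $z_0,\dots,z_J$ subdivide it in steps of length $\ell$. Then $J\ge\ell^{1-d}/C$, and $|z_i-z_k|\le20\ell$ implies $|i-k|\le C$. Let $U_s=\bigcup_iB_{s\ell}(z_i)$.

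Fix a small $b>0$ and set $t_1=b^2\ell^2$. In the unit cell we choose $w_0$ with $|w_0|\le b\ell^2$, such that $w_0=b\ell^2$ on $B_{6\ell}(z_0)$, $w_0\ge0$ on $U_6$, $w_0\le0$ outside $B_{7\ell}(z_0)$, and $w_0=-b\ell^2$ outside $U_7$.

Consider first the limit. Comparison with planes and paraboloids shows that, for $t\le t_1$, the set $\{\bar u<0\}$ lies above $-b\ell^2$, and lies above $t/2$ over $B_{3\ell}(z_0)$. For small $\mu>0$, the function
\[
t/2-\mu|x'-z_i|-(2b/\ell)(|x'-z_i|-3\ell)_+^3
\]
has nonzero gradient and Hessian $O(b)$ on $\{2\ell\le|x'-z_i|\le4\ell\}$. So it is a strict subsolution of \eqref{efflaw} there, and it is below $-b\ell^2$ on the outer boundary. Letting $\mu\to0$, we see by induction that $\{\bar u<0\}$ lies above $t/2$ over all of $U_3$.

Now let $E$ be a periodic $(g,\eps)$-subflow starting from the subgraph of $w_0$. Comparison with paraboloids shows that $E$ lies below $0$ outside $U_8$ for $t\le t_1$. Gluing the constants $i\ell$ with a partition of unity subordinate to the balls $B_{9\ell}(z_i)$, we obtain a function $L$ on $\bar U_8$ with $|DL|\le C$, $|D^2L|\le C/\ell$, and $|L-i\ell|\le C\ell$ on $B_{8\ell}(z_i)$. Since $g\le\min\{2,C|x_d|\}$, the graph of
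\[
\exp\big(Ct/\eps+(C\ell-L)/\sqrt\eps\big)
\]
is a strict supersolution of \eqref{law} over $U_8$, and it starts above $w_0$. At $(z_J,t_1)$ the exponent is at most $(Cb^2-1/C)\ell^2/\eps$. So this function is less than $\eps$ there, if $b$ is small.

We apply this to $E=\{u^\eps\ge-s\}-se_d$, with $s\in\eps\Z\cap[t_1/8,t_1/4]$. At the point $(z_J,t_1/3)$ and at time $t_1$ we get $u^\eps\le-t_1/8$, while $\bar u\ge0$.
\end{proof}

\section{The convex case}\label{secconv}

In this section $d=2$, $\LL=\{0\}$ and $g\in C^\infty$. Besides \eqref{data}, we assume that for some $A>0$
\begin{equation}\label{convdata}
\begin{gathered}
\text{each set $\{u_0\ge\lambda\}$, $\min u_0<\lambda\le\max u_0$, is a smooth convex body}\\
\text{with curvature in $[1/A,A]$.}
\end{gathered}
\end{equation}
This holds for a suitable truncation of the signed distance from a smooth, uniformly convex curve. Constants may now also depend on $g$ and $A$. The exponent $2/7$ comes from the next lemma, which says that a front with small slope $p$ is faster than a resonant one by an amount of order $p^4/\eps^2$.

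\begin{lemma}\label{quartic}
Let $G$ be smooth, periodic, positive and nonconstant, and let $c_0=c[G]$. There are $c_*>0$ and a smooth function $U(s,a)$, defined for small $a\ge0$, with $U_s>0$ and $U-s$ periodic in $s$, with the following property. Let $\varphi(x,t)$ be the sum of a quadratic function of $x$, with $|\varphi''|\le1$, and a linear function of $t$. Where $\hat a=\varphi'^2/\eps$ is small, the function $w=\eps U(\varphi/\eps,\hat a)$ satisfies $|w'|\le C|\varphi'|$, $|w''|\le C$ and
\[
\frac{w_t-w''-G(w/\eps)}{U_s}=\varphi_t-\varphi''-c_0-c_*\hat a^2+O\big(\hat a^3+\hat a|\varphi''|+\varphi''^2\big).
\]
\end{lemma}

\begin{proof}
Let $c_*=\av{G'^2/G}/c_0^2$, and define $z(\cdot,a)$ by
\[
\frac Gz=c_0-a\frac{G'}{c_0}+a^2\Big(c_*-\frac{(GG')'}{c_0^3}\Big).
\]
An integration by parts gives $\av{1/z}=1$. Since $z=G/c_0+aGG'/c_0^3+O(a^2)$, we have $az'+G/z=c_0+c_*a^2+O(a^3)$. Let $U_s=z(U,a)$ and $U(0,a)=0$. Then $w_t=z\varphi_t$, $w'=(z+2U_a\varphi'')\varphi'$ and
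\[
w''=\hat azz'+z\varphi''+4\hat aU_{sa}\varphi''+(4\hat aU_{aa}+2U_a)\varphi''^2 ,
\]
from which the statement follows.
\end{proof}

\subsection{The upper bound}

\begin{theorem}\label{convex}
Let $d=2$ and $g\in C^\infty$, and assume \eqref{convdata}. For every $\beta<2/7$ there is $C_\beta$ such that $\|u^\eps-\bar u\|\le C_\beta\,\eps^\beta$.
\end{theorem}

\begin{proof}
We may assume that $\beta>0$ and that $\eps$ is small.

\emph{Step 1: the approximating flows.}
Whatever the sign of $\bar g$, we take smooth even functions $c_j\uparrow\min\{\bar g,\bar c\}$, with $c_j\equiv\bar g$ if $\bar g\le0$. Let $u_j$ be the corresponding solutions, and let $\tilde u=\sup u_j$. We prove the estimate for $\tilde u$, which then equals $\bar u$ by Theorem \ref{main}.

A smooth, uniformly convex curve moving by $V=-H+c_j(\nu)$ stays smooth and uniformly convex, either forever or until it shrinks to a point \cite[Section 3.2]{CZ}. These flows bound the superlevel sets of $u_j$. As a function of the normal angle, $V$ solves $V_t=H^2(V_{\theta\theta}+V)$. Let $M(t)=\bar g-\max V$. At a maximum point of $V$ we have $0<H\le M$, so $M'\ge-|\bar g|M^2$. Hence, for $t\le T+1$,
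\begin{equation}\label{slow}
V\le\bar g-H_0,\qquad H_0:=\big(A+|\bar g|(T+1)\big)^{-1}.
\end{equation}
The set $\RR_*=\{e:\bar c(e)<\bar g-H_0/2\}$ is finite, and it is empty unless $\bar g>0$.

\emph{Step 2: the parameters.}
Let $r=\eps^\beta$ and $n=\lceil\eps^{-\gamma}\rceil$, with $\gamma>0$ so small that $\eps n^{30}\le r^{7/2}$ and $rn^{30}\le1$. Since $g$ is smooth, we can take $\sigma=\eps$. We now set
\[
\ell=rn^{-3},\qquad s=\ell/n,\qquad\tau=\ell^2/n,\qquad\Theta=C_2r,
\]
with $C_2$ large. Recalling that $N=n^{13}$ and $\Lambda(\cdot)\le C\sqrt{\,\cdot\,}$, we have
\[
Ns=o(1),\quad N\sqrt\eps+\Lambda(3\sigma+N\eps)=o(r),\quad\eps=o(r\tau),\quad\sqrt\eps/\ell=o(r^{3/4}).
\]
Let $K$ be the convex body, symmetric about $0$, whose radius of curvature at the normal $\nu$ is $\ell/(\vartheta+\eps)$, where $\vartheta=\dist(\nu,\RR)$. Its perimeter is at most $Cn^2\ell|\log\eps|\le r$. We will exclude contacts for two families of pairs $(E,D)$ with $\dist(E_0,D_0)\ge Cr$.

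By Lemma \ref{double}, at a contact we have $\vartheta=|\nu-e|<s$ for some $e\in\RR$. Let $p$ be the slope of $\nu^\perp$ in the coordinates $(x',h)$, so that $\vartheta\le|p|\le2\vartheta$. Along $\partial K$ the function $\log(\vartheta+\eps)$ is $1/\ell$-Lipschitz, and a disc of radius $\ell$ rolls inside $K$. Therefore
\begin{equation}\label{box}
K-k_0\supset\Big\{|x'|\le\frac\ell2,\ -\frac\ell2\le h\le px'-\frac{2(\vartheta+\eps)}\ell x'^2\Big\}.
\end{equation}

\emph{Step 3: $u^\eps\le\tilde u+Cr$.}
Let $E=\{u^\eps\ge\lambda+Cr\}$ and $D=\{\tilde u\le\lambda\}$, with $\lambda\ge\min u_0$, and suppose that there is a contact. The complement $\Omega$ of $D_{t_0}$ is an increasing union of superlevel sets of the $u_j$. It is convex, and $\nu$ is its outer normal at $y_0$. By \eqref{slow}, the approximating curves have $H\ge c_j-\bar g+H_0$. So the support function of $\Omega$ satisfies $\psi_{\theta\theta}+\psi\le4/H_0$ outside $\RR_*$, in the sense of distributions.

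Subtract from $\psi$ the support function of $x_0+K+B_{m_0}$. The difference is nonnegative and vanishes at $\nu$. If $\nu\notin\RR_*$, it is strictly concave near $\nu$, because $K$ has radius of curvature at least $n/2$ there. This is impossible. Thus $\nu=e\in\RR_*$ and $\bar g>0$. Let $c=\bar c(e)\ge0$.

By Lemma \ref{planes}, $E_{t_0-\tau}$ contains a point of height at least $x_0\cdot e-(c+r)\tau$. By \eqref{contact} and \eqref{box}, $D_{t_0-\tau}$ misses a rectangle of width $\ell$ and depth $\ell/3$, whose top has height at least $y_0\cdot e+(\Theta-c-2r)\tau$. We put the origin at the midpoint of this top, and shift time so that $t_0=\tau$. By \eqref{ball}, for $0\le t\le\tau$ the set $D_t$ misses $\{|x'|\le\ell/4,\ -\ell/5\le h\le-C\ell/n\}$. With $b=\sqrt n/\ell$, consider on $|x'|\le\ell/4$ the function
\[
w=(c-r/2)t-\ell n^{-3/4}e^{b^2t-b\ell/4}\cosh bx' .
\]
Its graph starts in the first rectangle, and its endpoints stay in the second. Its slope is $O(n^{-1/4})$, and $\bar c\ge c$ near $e$. Since $w''<0$ and $w_t<w''+c$, it is a strict subsolution of \eqref{efflaw}, and $D$ cannot cross it. But $w(0,\tau)\ge(c-r)\tau$, so $\Omega$ contains a point higher than $y_0$ by $(\Theta-3r)\tau$. This is a contradiction.

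\emph{Step 4: $u_j\le u^\eps+Cr$.}
Let $\psi(\cdot,t)$ be the support function of $\{u_j(\cdot,t)\ge\lambda\}$, with $\lambda>\min u_0$. Let $E_t$ be the body with support function $r^{-1}\int_t^{t+r}\psi$, up to $2r$ before the extinction time, and let $E_t$ be empty afterwards. Since $\psi_t=c_j-1/(\psi_{\theta\theta}+\psi)$, Jensen's inequality shows that $E$ is a $(g,0)$-subflow. The interior discs of radius $1/A$ and the comparison principle give $\partial_tu_j\ge-C$, so $E_t\supset\{u_j(\cdot,t)\ge\lambda+Cr\}$. Also, $E_0$ lies within $Cr$ of $\{u_0\ge\lambda\}$. It thus suffices to exclude a contact between $E$ and $D=\{u^\eps\le\lambda-Cr\}$.

Suppose that contacts occur along a sequence $\eps\to0$. The point of $\partial E_t$ with normal $\nu$ equals $x_0$ at time $t_0$, and moves with speed at most $C/r$. Its normal velocity is $(\psi(\nu,t+r)-\psi(\nu,t))/r$. As $\psi$ is Lipschitz in $\nu$ and $\psi_t(e)\le\bar c(e)$, \eqref{slow} shows that this velocity is at most $\min\{\bar g-H_0,\bar c(e)\}+C\vartheta/r$. We put the origin at $y_0$, which only shifts the medium. By \eqref{contact} and \eqref{box}, on $D\cap(B_{\ell/4}\times[t_0-\tau,t_0])$ we have
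\begin{equation}\label{parab}
h\ge\Pi(x',t):=px'-\frac\kappa2x'^2+V(t-t_0),
\end{equation}
where
\[
\kappa=r+C\vartheta/\ell=o(1),\qquad V=\min\{\bar g-H_0,\bar c(e)\}+\kappa-\Theta .
\]
Let $a=p^2/\eps$. We may assume that $a\to a_*\in[0,\infty]$. Since $\vartheta/\ell\le o(1)a^{1/2}r^{3/4}$, Young's inequality gives
\begin{equation}\label{young}
\kappa\le2r+o(1)a^2 .
\end{equation}

We apply Lemma \ref{speed} to $D$, with $f=-g$ and with the direction $-e$. If $e\notin\RR_*$, Lemma \ref{profile}(i) with a small fixed $\mu$ gives $V\ge\bar g-3H_0/4$. If $a_*=\infty$, Lemma \ref{profile}(ii) gives $V\ge\bar g-o(1)$. Both are false. So we may assume that $e\in\RR_*$ is fixed, $\bar g>0$ and $a_*<\infty$. If $g_e>0$ and $a_*>0$, Lemma \ref{profile}(iii), applied with $a_*$, gives $\liminf V>\bar c(e)$, which is also false.

Two cases remain. In both we use Lemma \ref{reduce} in the following form: if $w$ touches $D$ from below, with $w'=O(\sqrt\eps)$ and $w''=O(1)$, then
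\begin{equation}\label{below}
w_t\ge w''+g_e(w/\eps)-o(r).
\end{equation}

\emph{The case $g_e>0$, $a_*=0$.} We apply Lemma \ref{quartic} to
\[
\varphi=\Pi-\kappa x'^2-\kappa(t_0-t)+b\qquad\text{on }\{\kappa x'^2+\kappa(t_0-t)\le C\eps,\ t\le t_0\}.
\]
We increase the constant $b$ until $w$ meets $D$. By \eqref{parab} this happens for $|b|=O(\eps)$, at an interior point. There $\sqrt{\hat a}=\sqrt a+O(\sqrt\kappa)$, so that $\hat a^2\ge a^2/8-C\kappa^2$. Then \eqref{below} gives
\[
V\ge\bar c(e)+c_*a^2/16-C\kappa.
\]
By \eqref{young} it follows that $\Theta\le Cr$, which is false for large $C_2$.

\emph{The case $\min g_e\le0$.} Here $\bar c(e)=0$ and $V\le\kappa-\Theta$. Let $Y_0\in[1,2]$ maximize a primitive of $g_e-\bar g$, and solve
\[
W''=\bar g/2-g_e(W/\eps),\qquad W(0)=\eps Y_0,\quad W'(0)=0 .
\]
Then $W''(0)=-\bar g/2$ and $W'^2\ge\bar g(W(0)-W)$, so $W(x)\le2\eps-\bar gx^2/4$. We fix a large $B$, then a small $b>0$, and consider
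\[
w=W(x'-X(t))\qquad\text{for }|x'-X(t)|\le B\sqrt\eps,\quad t_1\le t\le t_0 .
\]
If $a<\sqrt r$, then $V\le-r$ by \eqref{young}, and we take $X=0$ and $t_0-t_1=B^2\eps/r$. If $a\ge\sqrt r$, then $\kappa=o(a)$, and we take
\[
X(t)=\frac{b\,\mathrm{sgn}(p)}{\sqrt\eps}(t_0-t),\qquad t_0-t_1=\frac{2B^2\eps}{b\sqrt a},
\]
so that $\Pi(X(t),t)\ge\frac12b\sqrt a\,(t_0-t)$.

In both situations the graph of $w$ stays in the region where \eqref{parab} holds. We have $\Pi(X(t),t)\ge0$ and $\Pi(X(t_1),t_1)\ge B^2\eps$, and $|\Pi'|\le(\sqrt{a_*}+1)\sqrt\eps$ on the domain of $w$. Hence $w<\Pi-\eps$ on the parabolic boundary. Moreover $|w_t|\le CBb\le\bar g/4$, so by \eqref{below} $w$ cannot touch $D$ from below. On the other hand $0\in D_{t_0}$ and $w(0,t_0)\ge\eps>\hat h(0)$. This contradiction ends the proof.
\end{proof}

\subsection{Optimality of the exponent}

\begin{theorem}\label{convexopt}
Let $g(x)=2+\cos2\pi x_2$. There is $u_0$ satisfying \eqref{convdata} such that, for all small $\eps$,
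\[
\|u^\eps-\bar u\|\ge\tfrac18\,\eps^{2/7}|\log\eps|^{-6}.
\]
\end{theorem}

\begin{proof}
Here $\bar c(\pm e_2)=c_0=\sqrt3$, and $\bar c=2$ elsewhere. We choose $c_j\ge c_0$ symmetric with respect to both axes, and let $\theta$ be the angle between $\nu$ and $e_2$.

For $0<v<c_0$, consider the arc with top at the origin and curvature $c_j-v\cos\theta$, for $|\theta|\le\pi$. Since $\int_0^\pi\cos\theta/(c_j-v\cos\theta)\,d\theta>0$, a horizontal segment closes it up to a $C^{1,1}$ convex body. This body, translated with velocity $ve_2$, is a subflow for $c_j$. As $j\to\infty$ and then $v\to c_0$, it converges to a body $\mathcal C$ whose arc has curvature $2-c_0\cos\theta$. Rounding the segment outwards, we obtain a smooth, uniformly convex body which contains $\mathcal C$ and coincides with it near the origin. Let $u_0$ be its truncated signed distance, positive inside. Then
\begin{equation}\label{tip}
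\bar u((0,c_0t),t)\ge0\qquad\text{for all }t\ge0 .
\end{equation}

We now write $x$ for the horizontal variable, and set $Q[w]=w''/(1+w'^2)+2\sqrt{1+w'^2}$. Let $S_v$ be the even solution of $Q[S_v]=v$ with $S_v(0)=0$. Fix a small $x_*>0$ such that, on $|x|\le x_*$, the top of the initial curve is the graph of $S_{c_0}$, and $|S_v'|\le1$ and $S_v''\le-1/C$ for $v$ near $c_0$. We put
\[
\ell=\eps^{2/7},\qquad b=|\log\eps|^2,\qquad\mu=\ell/b,\qquad t_1=b^{-2},
\]
and for $t\le t_1$, with $B$ a large constant, we define
\begin{align*}
W_1&=(c_0-\mu)t+\tfrac12\mu t_1-\ell^2-\mu x^2,\\
W_2&=(c_0-\mu)t+\tfrac12\mu t_1+S_{c_0-2\mu}(|x|-\ell)+Bt_1e^{2b^2t-bx_*}\cosh bx ,
\end{align*}
on $|x|\le5\ell$ and on $2\ell\le|x|\le x_*$ respectively.

Let $w_1$ be given by Lemma \ref{quartic} with $\varphi=W_1$. We have $\varphi_t-\varphi''-c_0=\mu$ and $w_1'^2=O(\eps)$, while
\[
\hat a^2\le C\mu^4\ell^4/\eps^2=C\mu/b^3 .
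\]
So $w_1$ is a strict supersolution of \eqref{law}.

The last term of $W_2$ has slope $O(1/b)$ and bounded second derivative. On $|x|\le x_*/2$ it is smaller than any power of $\eps$, together with its derivatives. Hence $|W_2'|\ge\ell/C$. A direct computation gives $\partial_tW_2\ge Q[W_2]+\mu$. We set
\[
w_2=W_2+\frac{\eps^2}{4\pi^2}\,\frac{(1+W_2'^2)^{3/2}}{W_2'^2}\cos\frac{2\pi W_2}\eps .
\]
Up to errors $O(\eps/\ell^2)=o(\mu)$, the correction leaves $W_2/\eps$ and the first derivatives of $W_2$ unchanged, and adds $-(1+W_2'^2)^{3/2}\cos(2\pi W_2/\eps)$ to $W_2''$. This cancels the oscillating part of the forcing, so $w_2$ is a strict supersolution too.

We have $w_i=W_i+O(\eps)$ and $S_{c_0}''(0)=\sqrt3-2$. It follows that $w_1<w_2$ at $|x|=2\ell$, and $w_2<w_1$ at $|x|=5\ell$. Taking the minimum on the overlap, we obtain a strict supersolution $w$ on $|x|\le x_*$.

Let $E=\{u^\eps\ge-\mu t_1/8\}$. By comparison with half-planes, $E_t$ lies below $S_{c_0}+\mu t_1/4+Ct$ over $|x|\le x_*$. We have $\ell^2=o(\mu t_1)$ and, for $2\ell\le|x|\le x_*$,
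\[
S_{c_0-2\mu}(|x|-\ell)\ge S_{c_0}(x)+\ell|x|/C-C\mu x^2\ge S_{c_0}(x).
\]
So $E$ lies strictly below $w$ at $t=0$, and also at $|x|=x_*$ if $B$ is large. It therefore lies below $w$ up to time $t_1$. Since $w(0,t_1)<c_0t_1$, we get $u^\eps((0,c_0t_1),t_1)<-\mu t_1/8$. Together with \eqref{tip}, this proves the theorem.
\end{proof}

\end{document}
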